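\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[total={6.25truein,9truein},centering]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
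\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\power}[2]{{#1 [\![ #2 ]\!]}}
\newcommand{\laurent}[2]{{#1 (\!( #2 )\!)}}

\begin{document}

\title[The Zilber--Pink conjecture for $t$-modules]{The Zilber--Pink conjecture for abelian Anderson $t$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
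We prove the analogue of the Zilber--Pink conjecture for subvarieties of any dimension in any abelian Anderson $t$-module of generic characteristic. No purity, uniformizability, semisimplicity, or separability is assumed. In this generality the special subvarieties include Frobenius-twisted subgroups that are not submodules, and we determine all of them. The Manin--Mumford and Mordell--Lang statements follow. We also obtain a lower bound, uniform along a subvariety, for the transcendence degree of hyperderivatives of Drinfeld logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an abelian variety over $\overline{\mathbb{Q}}$, for example a power of an elliptic curve. The period conjecture predicts that the algebraic relations among the logarithms of a point $x \in G(\overline{\mathbb{Q}})$ are governed by the smallest algebraic subgroup containing $x$. The conjecture of Zilber \cite{Zil02}, Pink \cite{Pin05}, and Bombieri--Masser--Zannier \cite{BMZ07} predicts how this subgroup behaves as $x$ moves in a subvariety $V$: it should be unexpectedly small only along finitely many subvarieties of $V$. This statement contains the Manin--Mumford and Mordell--Lang conjectures. A proof for abelian varieties over $\overline{\mathbb{Q}}$ was announced recently in \cite{OAI}.

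Over function fields, the place of $G$ is taken by Drinfeld modules and by Anderson's abelian $t$-modules \cite{And86}. The first question is well understood for Drinfeld modules, by work of Yu \cite{Yu97}, Papanikolas \cite{P08}, and Chang and Papanikolas \cite{CP12}. Namoijam \cite{Nam} showed, under a separability hypothesis, that linear relations over the endomorphism ring also explain all algebraic relations among the hyperderivatives of periods and logarithms. See \cite{MN} for periods of more general $t$-modules.

The literature on the second question is much thinner. Denis \cite{Den92} formulated analogues of the Manin--Mumford and Mordell--Lang conjectures. Scanlon \cite{Sca02} proved the former for powers of a Drinfeld module, and Ghioca \cite{Ghi05} proved cases of the latter. Demangos \cite{Dem} found that the formulation must be changed for general $t$-modules. Following work of Binyamini, Novikov, and Saettone \cite{BNS}, Saettone \cite{Sae} proved the corrected Manin--Mumford conjecture for pure uniformizable modules. For unlikely intersections proper, Brownawell and Masser \cite{BM22} stated a conjecture for curves in powers of the Carlitz module and proved it for the third power. In this paper we settle the question for all subvarieties of all abelian $t$-modules of generic characteristic.

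\subsection{Special subvarieties and unlikely intersections}

Let $q$ be a power of a prime $p$, let $k := \FF_q(\theta)$, and let $\KK$ be any algebraically closed field containing $k$. For a second variable $t$, put $\bA := \FF_q[t]$ and $\bk := \FF_q(t)$. Let $\tau$ be the $q$-th power map. A \emph{$t$-module} $E = (\GG_a^d, \phi)$ over $\KK$ is given by an $\FF_q$-algebra homomorphism $\phi : \bA \to \Mat_d(\KK[\tau])$ such that $\rd\phi_t - \theta$ is nilpotent. It is \emph{abelian} if $M := \Hom_{\FF_q}(E, \GG_a)$ is finitely generated over $\KK[t]$. The \emph{weights} of $E$ are the slopes of $M$ at $t = \infty$ (see \S\ref{S:motives}). A pure module has one weight, which is $1/r$ for a Drinfeld module of rank $r$.

We call an irreducible closed subvariety of $E$ \emph{special} if its torsion points are Zariski dense in it. Torsion translates of submodules are special, but there can be others. The following example is taken from \cite[Ex.~3.5]{BNS}. Let $q=p$, let $\mathfrak{C}_t = \theta + \tau$ be the Carlitz module, and let $\rho_t = (\theta^{1/p} + \tau)^p$. Then $\tau \rho_a = \mathfrak{C}_{a^p} \tau$ for all $a \in \bA$. Hence the curve $y = x^p$ in $\rho \times \mathfrak{C}$ is special, although no nonconstant $a \in \bA$ preserves it.

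Our first main result describes the special subvarieties. Explicit equations for them are given in \S\ref{S:standard}.

\begin{theorem}\label{T:Special}
Let $E$ be an abelian $t$-module of dimension $d$ over $\KK$.
\begin{enumerate}
\item[(a)] Every special subvariety is a translate of a connected algebraic subgroup by a torsion point.
\item[(b)] The variety $E$ is special, and the irreducible components of an intersection of special subvarieties are special.
\item[(c)] Suppose that no quotient of two weights of $E$ is of the form $p^j$ with $j \geq 1$, and let $p^e \geq d$. Then the special subvarieties are exactly the torsion translates of connected algebraic subgroups stable under $\phi_{t^{p^e}}$.
\end{enumerate}
\end{theorem}

By (b), an irreducible closed subvariety $Y \subseteq E$ lies in a smallest special subvariety $\langle Y \rangle$. Its \emph{defect} is $\delta(Y) := \dim \langle Y \rangle - \dim Y$. Following Habegger and Pila \cite{HP16}, we call $Y \subseteq V$ \emph{optimal in $V$} if $\delta(Y') > \delta(Y)$ for every irreducible closed $Y'$ with $Y \subsetneq Y' \subseteq V$. Our second main result is the Zilber--Pink conjecture for $E$ (proved as Theorem~\ref{T:Main}).

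\begin{theorem}\label{T:ZP}
Let $E$ be an abelian $t$-module over $\KK$. Every closed subvariety $V \subseteq E$ has only finitely many optimal subvarieties.
\end{theorem}

\begin{corollary}\label{C:Pink}
Let $E$ be an abelian $t$-module over $\KK$, and let $V \subseteq E$ be an irreducible closed subvariety.
\begin{enumerate}
\item[(a)] If $\langle V \rangle = E$, then the points of $V$ lying in special subvarieties of codimension greater than $\dim V$ are not Zariski dense in $V$.
\item[(b)] If $\Gamma \subseteq E(\KK)$ is an $\bA$-submodule with $\dim_{\bk} (\Gamma \otimes_{\bA} \bk) < \infty$, then $V \cap \Gamma$ is covered by finitely many translates of special subgroups, each contained in $V$.
\end{enumerate}
\end{corollary}

For a curve, (a) is a finiteness statement of the kind conjectured in \cite{BM22}. Part (b) is the Mordell--Lang statement. Part (a) also controls where the linear independence hypothesis of \cite{Nam} can fail, and so gives a uniform version of the theorem proved there. In the next statement, logarithms are taken in the completion of an algebraic closure of $\laurent{\FF_q}{1/\theta}$.

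\begin{corollary}\label{C:Hyper}
Let $\rho$ be a Drinfeld module of rank $r$ over $k^{\mathrm{sep}}$, and suppose that the fraction field $K_\rho$ of $\End(\rho)$ is separable over $k$. Let $V \subseteq \rho^w$ be an irreducible closed subvariety over $\overline{k}$ with $\langle V \rangle = \rho^w$. There is a dense open $V^\circ \subseteq V$ with the following property. If $(\Exp_\rho(u_1), \dots, \Exp_\rho(u_w)) \in V^\circ(k^{\mathrm{sep}})$ and $n \geq 1$, then the hyperderivatives of orders $0, \dots, n$ of the periods, the quasi-periods, the $u_i$, and their quasi-logarithms generate a field of transcendence degree at least
\[
(n+1)\bigl( r^2/[K_\rho:k] + r(w - \dim V) \bigr)
\]
over $\overline{k}$.
\end{corollary}

\subsection{Remarks on the proof and outline of the paper}

The proof is algebraic. To $x \in E$ we attach the generating series $\bff_x$ of its orbit under $\phi_t$. It satisfies the same Frobenius difference equation as an Anderson generating function, but it exists without uniformizability. A special subvariety through $x$ corresponds to additive relations among the entries of $\bff_x$. At $t = \theta$ these become relations on a formal logarithm of $x$, of bounded degree. That unlikely intersections force relations among periods is a principle going back to Andr\'e \cite{Andre}.

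Suppose that the relations have degree $h$ in $t$. We construct an auxiliary polynomial, of degree polynomial in $h$, which vanishes above $t = \theta^{1/p^\nu}$ on the variety they define. Such points were used by Anderson, Brownawell, and Papanikolas \cite{ABP04}. Here their large inseparable degree forces identical vanishing, much as in Stepanov's method. A descent on dimension in the spirit of \cite{Phi86} then shows that an optimal point has degree and height polynomial in $h$. On the other hand, we show that $h$ is logarithmic in the degree and height, so $h$ is bounded. This last estimate is an analogue of a theorem of Masser \cite{Mas88}. For earlier work on linear relations on Drinfeld modules and $t$-modules, see \cite{Chen}, \cite{CHN}.

The argument as written is not effective, and it does not cover finite characteristic or non-abelian $t$-modules. It is arranged as follows.
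\begin{itemize}
\item In \S\ref{S:Prelim} we make some reductions and collect facts on $t$-motives, generating series, and degrees.
\item In \S\ref{S:Rel} we study additive relations. They define a class of \emph{standard} subvarieties, and we prove that these are special.
\item In \S\ref{S:Masser} we prove the logarithmic bound for linear relations.
\item In \S\ref{S:ZP} we prove the finiteness theorem for standard subvarieties. It implies that special subvarieties are standard, and the results above follow.
\end{itemize}

\section{Preliminaries}\label{S:Prelim}

\subsection{Notation and reductions}\label{S:Not}

Choose $p^e \geq d$ and regard $E$ as an $\FF_p$-linear module over $\FF_p[t^{p^e}]$. It remains abelian and has the same torsion points. Its weights are multiplied by a common factor, and $\rd\phi_{t^{p^e}} = \theta^{p^e}$. Enlarging $\KK$ adds no torsion points, hence no special subvarieties. It also does not affect optimality, which can be tested on components of intersections of $V$ with special subvarieties. After renaming $t$ and $\theta$, we therefore assume from now on that
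\[
q = p, \qquad \rd\phi_t = \theta, \qquad \KK = \overline{C(\theta)},
\]
where $C$ is algebraically closed of infinite transcendence degree and $\theta \notin C$. In particular, an irreducible variety over an algebraically closed subfield of finite transcendence degree has generic points in $\KK$. We also assume $E \neq 0$. Auxiliary $t$-modules are not assumed to have scalar differential.

The \emph{twist} $f^{(j)}$ of a polynomial, rational function, or series is obtained by raising its coefficients to the power $p^j$ and leaving $t$ fixed. We twist matrices and varieties in the same way.

We use the standard fact that a closed subgroup of $\GG_a^r$ over an algebraically closed field is the zero set of additive polynomials. If that field is $\overline{F}$ and the subgroup is stable under $\Aut(\overline{F}/F)$, then by Galois descent and raising to a power of $p$ these polynomials can be taken over $F$.

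\subsection{$t$-motives and generating series}\label{S:motives}

A \emph{$t$-motive} is a left $\KK[t,\tau]$-module that is free of finite rank over $\KK[t]$ and finitely generated over $\KK[\tau]$, and on which $\tau$ has determinant $c(t-\theta)^d$ with $c \in \KK^\times$. We recall the following from \cite[\S1]{And86}. The functor $E \mapsto M$ is an anti-equivalence between abelian $t$-modules and $t$-motives, with $d = \dim E$. For $a \neq 0$, the map $\phi_a$ is \'etale and surjective with kernel $(\bA/a)^r$, where $r$ is the rank of $M$. A \emph{submodule} $B \subseteq E$ is a reduced connected subgroup stable under $\phi_t$. Submodules correspond to saturated $\tau$-stable $\KK[t]$-submodules $N \subseteq M$, and $N$ and $M/N$ are the $t$-motives of $E/B$ and $B$.

A \emph{$\tau$-space} is a finite dimensional $\KK(t)$-vector space with a bijective map $\tau$ that is semilinear for the twist. An example is $\cM := \KK(t) \otimes_{\KK[t]} M$. Homomorphisms between two $\tau$-spaces form a finite dimensional $\bk$-vector space. If both come from $t$-motives, then a homomorphism has a denominator in $\bA$. Indeed, a pole at a point $\alpha \notin \overline{\FF}_p$ would force poles at infinitely many $\alpha^{p^j}$.

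After tensoring with $\laurent{\KK}{1/t}$, a $\tau$-space has a functorial decomposition by slopes \cite[App.~B]{Lau96}. We normalize so that the part of slope $a/b$ has a $\power{\KK}{1/t}$-lattice $\cL$ with $\tau^b \cL = t^a \cL$. All slopes of a $t$-motive are positive. For in a part of slope $\leq 0$, the image of $M$ lies in a $\tau$-stable lattice, by finite generation over $\KK[\tau]$. This image is also stable under $t$, so it is zero.

Fix a column $\bmm$ whose $r$ entries are a $\KK[t]$-basis of $M$, and write $\tau \bmm = \Phi \bmm$. For a commutative $\KK$-algebra $R$ and $x \in E(R)$, set
\[
\bff_x := \sum_{i \geq 0} \bmm(\phi_{t^i}(x))\, t^{-i-1}.
\]
If $\bb_x$ denotes the polynomial part of $\Phi \bff_x$, then
\begin{equation}\label{E:diff}
\bff_x^{(1)} = \Phi \bff_x - \bb_x .
\end{equation}
The entries of $\bb_x$ are fixed polynomials in $t$ and $x$. The map $x \mapsto \bff_x$ gives an isomorphism of $\bA$-modules
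\begin{equation}\label{E:points}
E(R) \cong \bigl\{ \bff \in (\laurent{R}{1/t}/R[t])^r \mid \bff^{(1)} = \Phi \bff \bigr\}.
\end{equation}
Indeed, the right side is $\Hom_{\KK[t,\tau]}(M, \laurent{R}{1/t}/R[t])$, and taking the coefficient of $1/t$ identifies this with $\Hom_{\KK[\tau]}(M,R) = E(R)$.

\begin{lemma}\label{L:series}
The following hold for any abelian $t$-module, whether or not $\rd\phi_t$ is scalar.
\begin{enumerate}
\item[(a)] The equation $\bz^{(1)} = \Phi \bz$ has no nonzero solution in $\laurent{\KK}{1/t}^r$.
\item[(b)] A point $x \in E(\KK)$ is torsion if and only if $\bff_x \in \KK(t)^r$. In that case the least monic denominator of $\bff_x$ lies in $\bA$ and kills $x$.
\item[(c)] Let $R$ be a finite local $\KK$-algebra, and let $u \in \Lie E \otimes R$ have nilpotent coordinates. Then $\bff_{\Exp(u)} \in (R \otimes \KK(t))^r$. Its polar part at $t = \theta$ is $\rd\bmm\,(t - \rd\phi_t)^{-1} u$, which vanishes only if $u = 0$.
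\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $0$ is not a slope. If $\bff_x$ is rational with least monic denominator $g$, then \eqref{E:diff} gives $g^{(1)} \mid g$, so $g \in \bA$. Now (b) follows from \eqref{E:points}. For (c), write $\bmm(\Exp(u)) = \sum_j C_j u^{(j)}$, where $C_0 = \rd\bmm$. The functional equation of the formal exponential gives
\[
\bff_{\Exp(u)} = \sum_j C_j \bigl(t - \rd\phi_t^{(j)}\bigr)^{-1} u^{(j)},
\]
a finite sum. The term $j=0$ is the polar part at $\theta$. If it vanishes, then the differential of every entry of every $t^i\bmm$ kills $u$, so $u=0$.
\end{proof}

For our $E$ we have $(t-\theta)M \subseteq \tau M$. Hence $\rd\bmm$ identifies $\Lie E$ with $\ker \Phi(\theta) \subseteq \KK^r$, and the polar part in (c) is $u/(t-\theta)$. Also $(t-\theta)\Phi^{-1}$ has polynomial entries. We denote its value at $t=\theta$ by $\Theta$, so that $\Theta\,\Phi(\theta) = \Phi(\theta)\,\Theta = 0$.

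\subsection{Fibers}\label{S:fibers}

Let $X$ be a closed subset of an affine space over $\KK(t)$, and let $\alpha \in \KK$. We write $X_\alpha$ for the fiber at $t = \alpha$ of the Zariski closure of $X$ over $\KK[t]$. Its points are the reductions of those points of $X$ over an algebraic closure of $\laurent{\KK}{t-\alpha}$ that have integral coordinates. Thus if $X$ is stable under translation by a subgroup $U$, then $X_\alpha$ is stable under the group $U_\alpha$. If $X$ is a coset of $U$, then $X_\alpha$ is empty or a coset of $U_\alpha$. The symbol $X^{(1)}_\alpha$ means the fiber of $X^{(1)}$ at $\alpha$.

We call a property of $\alpha \in \KK$ \emph{transportable} if it holds for all but finitely many $\alpha$, and if for $\alpha \neq \theta$ it holds at $\alpha$ exactly when it holds at $\alpha^{1/p}$. Since $\theta$ is transcendental, a transportable property holds at both $\theta$ and $\theta^{1/p}$: start from $\theta^{p^j}$ and from $\theta^{p^{-j}}$ respectively, with $j$ large.

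\subsection{Degrees}\label{S:degrees}

We use B\'ezout's inequality over an arbitrary field in the following form. If an irreducible $Z \subseteq \Aff^n$ is intersected with any number of hypersurfaces of degree at most $\Delta$, then the degrees of the components add up to at most $\Delta^n \deg Z$. Over an algebraically closed field, $Z$ is the zero set of polynomials of degree at most $\deg Z$, and linear projections do not increase degrees.

\begin{lemma}\label{L:Hilbert}
Let $Z \subseteq \Aff^a \times \Aff^b$ be irreducible of dimension $z$ over $C$, and suppose that its projection to $\Aff^a$ has dimension at most $z_1$. For $N_1 \geq N_2 \geq 1$, the restrictions to $Z$ of the polynomials of bidegree at most $(N_1,N_2)$ form a space of dimension at most
\[
2^z (\deg Z) (N_1/N_2)^{z_1} N_2^z + z.
\]
\end{lemma}

\begin{proof}
Let $\overline{Z} \subseteq \mathbb{P}^a \times \mathbb{P}^b$ be the closure, and let $H_1, H_2$ be the hyperplane classes. Each number $H_1^i H_2^{z-i} \overline{Z}$ counts isolated points of a linear section of $Z$, so it is at most $\deg Z$. It is zero for $i > z_1$. Hence the image of $\overline{Z}$ under the embedding of bidegree $(N_1,N_2)$ has degree $\Delta \leq 2^z (\deg Z)(N_1/N_2)^{z_1} N_2^z$. An irreducible variety of degree $\Delta$ and dimension $z$ spans a projective space of dimension less than $\Delta + z$.
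\end{proof}

\section{Additive relations and standard subvarieties}\label{S:Rel}

The subgroup $y = x^p$ of the introduction comes from a relation among the entries of $\bff_x$ that is additive but not linear. In this section we show that all such relations have a common description of finite type, and we compute the subvarieties they define.

\subsection{Systems of additive relations}

Let $\cP$ be the space of additive polynomials over $\KK(t)$ in $\bz = (z_1, \dots, z_r)^{\mathsf T}$, with $(\tau\lambda)(\bz) := \lambda^{(1)}(\Phi \bz)$. We identify the linear forms with $\cM$. For a $\tau$-subspace $\cN \subseteq \cM$, let $\cN^{[j]}$ be the span of the $p^j$-th powers of its elements. This is the base change of $\cN$ by the $p^j$-th power map of $\KK(t)$, a construction which applies to any $\tau$-space and multiplies slopes by $p^j$. We have $\cP = \bigoplus_{j \geq 0} \cM^{[j]}$.

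An element of $\cP$ without linear term is uniquely of the form $\sum_{i=0}^{p-1} t^i \lambda_i^p$ with $\lambda_i \in \cP$. A \emph{system} is a $\tau$-stable subspace $\cR \subseteq \cP$ such that
\begin{equation}\label{E:Cartier}
\sum_{i=0}^{p-1} t^i \lambda_i^p \in \cR \iff \lambda_0, \dots, \lambda_{p-1} \in \cR .
\end{equation}
Intersections of systems are systems, and so is $\cR_{\cN} := \bigoplus_j \cN^{[j]}$. For $x \in E(\KK)$,
\[
\cR_x := \{ \lambda \in \cP \mid \lambda(\bff_x) \in \KK(t) \}
\]
is a system. This follows from \eqref{E:diff} and from the fact that $1, t, \dots, t^{p-1}$ is a basis of both $\KK(t)$ and $\laurent{\KK}{1/t}$ over their $p$-th powers. We let $U(\cR) \subseteq \GG_a^r$ be the zero set of $\cR$. Note that $\Phi\, U(\cR) = U(\cR)^{(1)}$.

\begin{lemma}\label{L:systems}
There is $j_0 \geq 0$, depending only on $E$, such that the following hold for all systems $\cR$ and $\cR'$. Under the hypothesis of Theorem~\ref{T:Special}(c) we can take $j_0 = 0$.
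\begin{enumerate}
\item[(a)] The space $\cR$ is spanned by the $p^i$-th powers, $i \geq 0$, of its elements of degree at most $p^{j_0}$.
\item[(b)] The group $U(\cR)$ is geometrically connected. It is the kernel of a smooth homomorphism $\beta : \GG_a^r \to \GG_a^{l}$ with coordinates in $\cR$.
\item[(c)] We have $U(\cR \cap \cR') = U(\cR) + U(\cR')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_{\min}, w_{\max} > 0$ be the extreme weights, and choose $p^{j_0} w_{\min} \geq w_{\max}$. We may check (a) over $\laurent{\KK}{1/t}$, where $\cR$ is the direct sum of its slope parts $\cR_\omega$. If $\omega$ is not a weight of $E$, then the elements of $\cR_\omega$ have no linear term. By \eqref{E:Cartier}, $\cR_\omega$ is then spanned by $p$-th powers of elements of $\cR_{\omega/p}$. If $\omega$ is a weight, then the elements of $\cR_\omega$ have degree at most $p^{j_0}$, and they are linear under the hypothesis of Theorem~\ref{T:Special}(c). This proves (a).

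The slope grading defines an action of $\GG_m$ on $\GG_a^r$ over $\laurent{\KK}{1/t}$ that contracts everything to $0$. It preserves $U(\cR)$, which is therefore geometrically connected. Next, $\cP$ is a free left module of rank $r$ over the ring of additive polynomials in one variable over $\KK(t)$. Left ideals of this ring are principal, so the submodule $\cR$ has a basis $\beta_1, \dots, \beta_l$. By \eqref{E:Cartier} the linear terms of the $\beta_i$ are linearly independent. This gives (b).

Since $\beta$ is smooth and surjective, an element of $\cP$ vanishing on $U(\cR)$ factors through $\beta$, and so lies in $\cR$. The closed subgroup $U(\cR) + U(\cR')$ is the zero set of the elements of $\cP$ that vanish on it, and these form $\cR \cap \cR'$.
\end{proof}

\subsection{Standard subvarieties}\label{S:standard}

The elements of $\cP_0 := \bigoplus_{j \leq j_0} \cM^{[j]}$ with coefficients in $\KK[t]$ form a $t$-motive $P_0$. Indeed, $P_0$ is generated over $\KK[\tau]$ by the $t^i m^{p^j}$, where $j \leq j_0$, $i < p^j$, and $m$ runs through generators of $M$.

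We use a result of Gabber \cite[Prop.~2.14]{Del90}. In an abelian category that is linear over a field, with objects of finite length and finite dimensional spaces of homomorphisms, the category of subquotients of finite sums of copies of a given object has a projective generator. Apply this to $\cP_0$. We obtain a $\tau$-space $\cM'$ such that every $\tau$-subspace of $\cP_0$ is a sum of images of $\cM'$. Being a subquotient of a power of $\cP_0$, it comes from a $t$-motive $M'$.

Let $E' = (\GG_a^{d'},\phi')$ be the corresponding $t$-module. We mark its data $r'$, $\bmm'$, $\Phi'$, $\bff'$, $\bb'$ with a prime. Choose $\psi_1, \dots, \psi_s \in \Hom(M', P_0)$ forming a $\bk$-basis of $\Hom(\cM', \cP_0)$. For $\ba = (a_i) \in \bA^s$, put $\bl_\ba := \sum a_i \psi_i(\bmm')$. This is a column of additive polynomials over $\KK[t]$, and
\begin{equation}\label{E:equivariant}
\bl_\ba^{(1)}(\Phi \bz) = \Phi' \bl_\ba(\bz).
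\end{equation}
By \eqref{E:points} there is a homomorphism of algebraic groups $\pi_\ba : E \to E'$ with
\[
\bff'_{\pi_\ba(x)} \equiv \bl_\ba(\bff_x) \quad \text{modulo polynomials in $t$}.
\]
We have $\pi_\ba = \sum \phi'_{a_i} \circ \pi_i$, where $\pi_1, \dots, \pi_s$ correspond to the unit vectors. The $\pi_i$ need not commute with $t$, but they do if $j_0 = 0$.

For an $\bA$-submodule $\Lambda \subseteq \bA^s$, let $H_\Lambda \subseteq E$ be the subgroup scheme $\bigcap_{\ba \in \Lambda} \ker \pi_\ba$. A \emph{standard subvariety} is an irreducible component of some $H_\Lambda$. Components of intersections of standard subvarieties are standard. The smallest standard subvariety through $x$ is a component of $H_{\Lambda_x}$, where
\[
\Lambda_x := \{ \ba \in \bA^s \mid \pi_\ba(x) = 0 \}.
\]
For a system $\cR$, let $\Lambda(\cR)$ be the set of $\ba$ such that all entries of $\bl_\ba$ lie in $\cR$. These entries span $\cR \cap \cP_0$, so they generate $\cR$ in the sense of Lemma~\ref{L:systems}(a). By Lemma~\ref{L:series}(b), we have $\ba \in \Lambda(\cR_x)$ exactly when $\pi_\ba(x)$ is torsion. So $\Lambda_x$ has finite index in $\Lambda(\cR_x)$.

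Let $\fh_\Lambda \subseteq \Lie E$ be the subgroup scheme of all $u$ such that $\bl_\ba\bigl(u/(t-\theta)\bigr)$ has no pole at $t = \theta$ for any $\ba \in \Lambda$. It is defined by additive polynomials of degree at most $p^{j_0}$. It does not change if $\Lambda$ is replaced by a submodule of finite index. We write $\fh(\cR) := \fh_{\Lambda(\cR)}(\KK)$.

\begin{proposition}\label{P:log}
Let $\Lambda \subseteq \bA^s$ be a submodule, and let $\cR, \cR'$ be systems.
\begin{enumerate}
\item[(a)] The exponential identifies the formal completions at $0$ of $\fh_\Lambda$ and $H_\Lambda$. In particular $\dim H_\Lambda = \dim \fh_\Lambda$.
\item[(b)] If $U = U(\cR)$, then $\fh(\cR) = \Theta\bigl(U^{(1)}_\theta\bigr)$.
\item[(c)] We have $\fh(\cR \cap \cR') = \fh(\cR) + \fh(\cR')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x = \Exp(u)$ with $u$ nilpotent. By Lemma~\ref{L:series}(c) for $E'$, we have $\pi_\ba(x) = 0$ if and only if $\bl_\ba(\bff_x)$ has no pole at $\theta$. By the same lemma for $E$, and by additivity, this function has the same polar part as $\bl_\ba(u/(t-\theta))$. This proves (a).

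For (b), put $\cO_\alpha := \power{\KK}{t-\alpha}$ and $F_\alpha := \laurent{\KK}{t-\alpha}$, and consider two properties of $\alpha$.
\begin{enumerate}
\item[(i)] The reduction map $U(F_\alpha) \cap \cO_\alpha^r \to U_\alpha(\KK)$ is surjective.
\item[(ii)] If $\bz \in F_\alpha^r$ and $\bl_\ba(\bz)$ is integral for all $\ba \in \Lambda(\cR)$, then $\bz \in U(F_\alpha) + \cO_\alpha^r$.
\end{enumerate}
For all but finitely many $\alpha$, the map $\beta$ of Lemma~\ref{L:systems}(b) is smooth over $\cO_\alpha$, and its coordinates are additive polynomials over $\cO_\alpha$ in the entries of these $\bl_\ba$. By Hensel's lemma $\beta$ is then surjective on $\cO_\alpha$-points, and (i) and (ii) hold. For $\alpha \neq \theta$, the bijection $\bz \mapsto (\Phi \bz)^{(-1)}$ from $F_\alpha^r$ to $F_{\alpha^{1/p}}^r$ respects $U$ and integrality. By \eqref{E:equivariant} it also respects the integrality of $\bl_\ba(\bz)$. So both properties are transportable.

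Let $\by \in U^{(1)}_\theta$. By (i) at $\theta^{1/p}$, it lifts to an integral point $\by(t) \in U^{(1)}(F_\theta)$. Then $\Phi^{-1}\by(t) \in U(F_\theta)$ has polar part $\Theta\by/(t-\theta)$, so $\Theta\by \in \fh(\cR)$. Conversely, let $u \in \fh(\cR)$. By (ii) at $\theta$, some $\bz \in U(F_\theta)$ has polar part $u/(t-\theta)$. As $\Phi(\theta)u = 0$, the point $\Phi\bz$ is integral. Its reduction $\by \in U^{(1)}_\theta$ satisfies $\Theta\by = u$.

Finally, put $U' = U(\cR')$. The property $(U+U')_\alpha = U_\alpha + U'_\alpha$ holds for all but finitely many $\alpha$ by constructibility, and it is transportable as above. So (c) follows from (b) and Lemma~\ref{L:systems}(c).
\end{proof}

\subsection{Density of torsion points}

\begin{lemma}\label{L:cosets}
Let $B \subseteq E$ be the submodule corresponding to a $\tau$-subspace $\cN \subseteq \cM$. Every translate of $B$ by a torsion point is standard, and $\fh(\cR_\cN) = \Lie B$.
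\end{lemma}

\begin{proof}
By Lemma~\ref{L:series}(b), we have $\cR_\cN \subseteq \cR_y$ if and only if the image of $y$ in $E/B$ is torsion. Since $B$ is divisible, this means $y \in B + E_{\mathrm{tor}}$. With $\Lambda = \Lambda(\cR_\cN)$ we obtain
\[
B + E_{\mathrm{tor}} = \bigcup_{0 \neq g \in \bA} H_{g\Lambda}(\KK).
\]
Taking generic points on both sides, we see that the torsion translates of $B$ are exactly the components of the $H_{g\Lambda}$. The last assertion follows from Proposition~\ref{P:log}(a), because $\fh(\cR_\cN)$ is a linear space by Proposition~\ref{P:log}(b).
\end{proof}

\begin{proposition}\label{P:dense}
Every standard subvariety is special.
\end{proposition}

\begin{proof}
We use induction on the dimension of the standard subvariety $H$. Let $x \in H$ be generic over a field of definition of $H$, $E'$, and the $\pi_i$. Then $H$ is the smallest standard subvariety through $x$. Put $\cN := \cR_x \cap \cM$. If $\cN = \cM$, then $x$ is torsion, and $H = \{x\}$ by Lemma~\ref{L:cosets}. Otherwise choose $\cN \subset \cN_1 \subseteq \cM$ such that $\cS := \cN_1/\cN$ is a simple $\tau$-space. We claim that
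\begin{equation}\label{E:claim}
\cR_x \cap \cR_{\cN_1} = \cR_\cN .
\end{equation}

For a nonzero $\tau$-space, let $\mu$ be the degree of $\det \tau$ divided by the dimension. Restriction of scalars to $\KK(t^{p^j})$ divides $\mu$ by $p^j$. Over that field, $\cS^{[j]}$ is a direct sum of $p^j$ copies of the space of $p^j$-th powers of elements of $\cS$, which is simple and has invariant $\mu(\cS) > 0$. So every composition factor of $\cS^{[j]}$ has invariant $p^j \mu(\cS)$, and distinct $\cS^{[j]}$ share no composition factor. It follows that the subspace
\[
(\cR_x \cap \cR_{\cN_1})/\cR_\cN \subseteq \bigoplus_{j \geq 0} \cS^{[j]}
\]
is the sum of its intersections with the $\cS^{[j]}$. But $\cR_x \cap \cM^{[j]} = \cN^{[j]}$ by \eqref{E:Cartier}, so these intersections vanish. This proves \eqref{E:claim}.

Let $B \supset B_1$ be the submodules corresponding to $\cN \subset \cN_1$. By Lemma~\ref{L:cosets} and its proof, $H \subseteq \zeta + B$ for a torsion point $\zeta$. By \eqref{E:claim} and Proposition~\ref{P:log}(c), the addition map $\fh(\cR_x) \times \Lie B_1 \to \Lie B$ is surjective, hence flat. By Proposition~\ref{P:log}(a), a function vanishing on the closed subgroup $(H-x) + B_1$ therefore vanishes on the completion of $B$ at $0$. So $(H-x) + B_1 = B$, and the map $H \to B/B_1$, $y \mapsto y - \zeta$, is surjective and open.

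The $t$-module $B/B_1$ is simple and has infinitely many torsion points, so these are dense in it. The fibers above them thus have dense union in $H$. Each of these fibers is the intersection of $H$ with a torsion translate of $B_1$. Its components are standard of smaller dimension, and so they are special by induction.
\end{proof}

\section{Linear relations among points}\label{S:Masser}

\subsection{A logarithmic bound}

For a function field $L/C$ in one variable and a divisor $D$, let $\cL(D)$ be the Riemann--Roch space. In this section $c$ denotes positive constants depending only on $E'$ and $s$.

\begin{proposition}\label{P:Masser}
Let $L \subseteq \KK$ be a finite extension of $C(\theta)$ over which $E'$ and $\bmm'$ are defined, and let $y_1, \dots, y_s \in E'(L)$. Let $D$ be an effective divisor of degree at most $\Delta$, where $\Delta \geq 2$. Suppose that $\cL(D)$ contains $\theta$ and all coefficients of $\Phi'$, of $(t-\theta)^{d'}\Phi'^{-1}$, and of the $\bb'_{y_i}$. Then
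\[
\Lambda := \Bigl\{ \ba \in \bA^s \Bigm| \sum \phi'_{a_i}(y_i) = 0 \Bigr\}
\]
has a submodule of finite index generated by vectors of degree at most $c \log \Delta$.
\end{proposition}

\begin{proof}
Let $\varrho$ be the rank of $\Lambda$, which we may assume is positive. Put $n := s + r'$, let $\bB$ be the matrix with columns $\bb'_{y_i}$, and set
\[
G := \begin{pmatrix} I_s & 0 \\ -\bB & \Phi' \end{pmatrix}.
\]
For $\ba \in \Lambda$, the column $\bv = (\ba, \sum a_i \bff'_{y_i})$ lies in $L[t]^n$ and satisfies $\bv^{(1)} = G\bv$. If the coefficients of $\bv$ have maximal pole order $o \geq 0$ at a place where $D$ has multiplicity $m$, then $po \leq o + m$. So these coefficients lie in $\cL(D)$.

\emph{Step 1: a congruence.} Choose a place of $L$ outside the support of $D$, with uniformizer $z$. Let $\cO \subseteq L(t)$ be the ring of the associated Gauss valuation. A bar denotes reduction to the residue field $C(t) \subseteq \cO$. We have $G \in \GL_n(\cO)$. Let $V_j := \cL(jD) \otimes_C C(t) \subseteq \cO$. Its dimension $l_j$ over $C(t)$ is at most $j\Delta+1$, and its nonzero elements have order at most $j\Delta$ in $z$.

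Fix an integer $J_0 \leq c\Delta$ such that $(1 - \frac{1}{2s})^{-J} > 2J\Delta + 1$ for all $J \geq J_0$. Put $J_{i+1} := pJ_i + d' + 2$. Let $\nu$ be minimal with $p^\nu > 2nJ_{2n}\Delta$, so that $\nu \leq c \log \Delta$. With $G_\nu := G^{(\nu-1)} \cdots G^{(1)} G$, define the $\cO$-module
\[
\cG := \{ (\bv,\bw) \in \cO^n \times \cO^n \mid G_\nu \bv \equiv \bw \bmod z^{p^\nu} \}.
\]
Let $\cG_j := \cG \cap V_j^{2n}$, and let $\cK_j$ be its span over $L(t)$. For $\bv$ attached to $\ba \in \Lambda$ as above, we have $G_\nu \bv = \bv^{(\nu)}$, so $(\bv, \overline{\bv}^{(\nu)}) \in \cG_1$. Multiplying these vectors by $V_{j-1}$ gives
\begin{equation}\label{E:lower}
\dim_{C(t)} \cG_j \geq \varrho\, l_{j-1}.
\end{equation}

Define
\[
\varphi(\bv,\bw) := \bigl(G^{-1}\bv^{(1)},\ (\overline{G}^{(\nu)})^{-1} \bw^{(1)}\bigr).
\]
Since $G_\nu^{(1)} G = G^{(\nu)} G_\nu$ and $G^{(\nu)} \equiv \overline{G}^{(\nu)} \bmod z^{p^\nu}$, the map $\varphi$ preserves $\cG$. Thus $(t-\theta)^{d'}\varphi$ maps $\cG_{J_i}$ into $\cG_{J_{i+1}}$. There is $i \leq 2n$ with $\cK_{J_i} = \cK_{J_{i+1}}$. Call this space $\cK$, and put $J := J_i$. Then $\cK$ is stable under $\varphi$, and $\cK_j = \cK$ for $J \leq j \leq 2J$.

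\emph{Step 2: $\cK$ is spanned by true relations.} The first $s$ coordinates of $\bv$ and $\bw$ are congruent modulo $z^{p^\nu}$ on $\cG$, so they are equal on $\cG_J$ and on $\cK$. Let $\cK^0 \subseteq \cK$ be the subspace where they vanish. We show that $\cK^0 = 0$.

Over $\KK(t)$, the space $\cK^0$ is a $\tau$-subspace of the direct sum of the duals of two $\tau$-spaces, with matrices $\Phi'$ and $\overline{\Phi'}^{(\nu)}$. Consider the sum of the orders of $\det \tau$ at all $\theta^{p^j}$, $j \in \mathbb{Z}$. It does not depend on a basis. It is positive for a nonzero subquotient of the first space, which comes from a $t$-motive. It is zero for a subquotient of the second, whose matrix is polynomial with determinant vanishing only at a point of $C$. So the two summands share no composition factor, and $\cK^0$ is the sum of its intersections with them. If $\cK^0 \neq 0$, then $\cK$ has a nonzero element with $\bv = 0$ or $\bw = 0$. By Cramer's rule there is such an element in $\cG_{2nJ}$. It is divisible by $z^{p^\nu}$, contrary to the choice of $\nu$.

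So $\cK$ embeds in $L(t)^s$. The image is stable under twisting, so its reduced echelon basis lies in $\bk^s$. The corresponding basis vectors of $\cK$ are fixed by $\varphi$. For each of them, $\bv = (\ba, R)$ satisfies $\bv^{(1)} = G\bv$, and Lemma~\ref{L:series}(a) gives
\begin{equation}\label{E:rational}
\sum a_i \bff'_{y_i} = R \in L(t)^{r'} .
\end{equation}
By Lemma~\ref{L:series}(b), a nonzero multiple of $\ba$ lies in $\Lambda$. Hence $\dim \cK = \varrho$.

\emph{Step 3: a small basis.} By the choice of $J_0$, there is $j$ with $J < j \leq 2J$ and $l_{j-1} \geq (1 - \frac{1}{2s}) l_j$. The space $\cG_j$ is the kernel of a matrix over $C[t]$ with $2nl_j$ columns and entries of degree at most $c\nu$. By the splitting of vector bundles on $\mathbb{P}^1$, it has a basis of polynomial vectors whose degrees add up to at most $2nl_j \cdot c\nu$. At most $l_j/3$ of them have degree greater than $6nc\nu$. By \eqref{E:lower}, more than $(\varrho - 1) l_j$ vectors remain. An $L(t)$-subspace of dimension $\varrho - 1$ meets $V_j^{2n}$ in dimension at most $(\varrho-1)l_j$, so the remaining vectors span $\cK$.

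By Cramer's rule, the entries of $\ba$ and $R$ in \eqref{E:rational} are therefore quotients of polynomials of degree at most $c\nu$. Clear the denominators of $\ba$, and then apply Lemma~\ref{L:series}(b). This gives $\varrho$ independent elements of $\Lambda$ of degree at most $c\nu$.
\end{proof}

\section{Unlikely intersections}\label{S:ZP}

\subsection{Geometric Kummer theory}

\begin{proposition}\label{P:Kummer}
Let $V^* \subseteq E$ be an irreducible closed subvariety, with function field $F$ and generic point $\tilde{x} \in E(F)$. There is a system $\cR'$ with the following properties.
\begin{enumerate}
\item[(a)] For $\ba \in \Lambda(\cR')$, the map $\pi_\ba$ is constant on $V^*$.
\item[(b)] Let $I \subseteq F(t)[\by]$ be an ideal stable under $\tau : Q \mapsto Q^{(1)}\bigl(\Phi^{(1)}\by - \bb_{\tilde{x}}^{(1)}\bigr)$. Then the zero set of $I$ is stable under translation by $U(\cR')^{(1)}$.
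\end{enumerate}
\end{proposition}

\begin{proof}
Choose $x_i \in E(F^{\mathrm{sep}})$ with $\phi_t(x_0) = \tilde{x}$ and $\phi_t(x_{i+1}) = x_i$. Then $\be := -\sum_{i \geq 0} \bmm(x_i) t^i$ satisfies $\be^{(1)} = \Phi\be - \bb_{\tilde{x}}$. For $\sigma \in \Aut(\overline{F}/F)$, the points $\sigma x_i - x_i$ are torsion. So $\gamma_\sigma := \sigma\be - \be$ lies in $\power{\KK}{t}^r$, and $\gamma_\sigma^{(1)} = \Phi\gamma_\sigma$. Let $\cR'$ be the set of $\lambda \in \cP$ vanishing on all $\gamma_\sigma$. It is a system, for the same reasons as $\cR_x$.

(a) For $\ba \in \Lambda(\cR')$, the series $\bl_\ba(\be)$ is fixed by every $\sigma$, so it has coefficients in $F$. The two-sided series
\[
\bh = \sum_{i \in \mathbb{Z}} \bh_i t^i := \bl_\ba(\bff_{\tilde{x}}) - \bl_\ba(\be)
\]
satisfies $\bh^{(1)} = \Phi'\bh$ by \eqref{E:equivariant}. By \eqref{E:points}, the part of $t^{-i}\bh$ with negative exponents is $\bff'_{y_i}$ for some $y_i \in E'(F)$. We have $y_0 = \pi_\ba(\tilde{x})$ and $\phi'_t(y_{i+1}) = y_i$.

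Fix a discrete valuation of $F$ trivial on $\KK$, and let $o_i \geq 0$ be the pole order of $\bh_i$. Then $p\,o_i \leq \max\{ o_{i-j} \mid 0 \leq j \leq \deg \Phi'\}$, so $o_i = 0$ for large $i$. The coordinates of $y_i$ are $\KK$-linear combinations of entries of $\bh_{i-1}, \dots, \bh_{i-c}$ for a fixed $c$. Hence $y_i$ is integral for large $i$, and so is $y_0$. Since the valuation was arbitrary, $y_0 \in E'(\KK)$.

(b) As $\Phi(0)$ is invertible, Lang's theorem gives $\Psi \in \GL_r(\power{\KK}{t})$ with $\Psi^{(1)} = \Phi\Psi$. The coordinates $\bw := (\Psi^{(1)})^{-1}(\by - \be^{(1)})$ on $\laurent{\overline{F}}{t}[\by]$ are fixed by $\tau$. Taking reduced echelon bases in each bounded degree, we see that the extension of $I$ to this ring is generated by elements of $\laurent{\FF_p}{t}[\bw]$. The extended ideal is stable under $\sigma$, and $\sigma$ acts on these generators as the substitution $\by \mapsto \by - \gamma_\sigma^{(1)}$. So every $\gamma_\sigma^{(1)}$ lies in the stabilizer of the zero set of $I$.

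By \S\ref{S:Not}, this stabilizer is the zero set of additive polynomials over $F[t]$. Expand one of them in a $\KK$-basis of $F$. Each component vanishes on all $\gamma_\sigma^{(1)}$, so it lies in $\cR'^{(1)}$. Therefore the stabilizer contains $U(\cR')^{(1)}$.
\end{proof}

\subsection{Finiteness of optimal subvarieties}

In this subsection, $\langle Y \rangle$, the defect, and optimality are defined using standard subvarieties in place of special ones.

\begin{theorem}\label{T:Main}
Every closed subvariety $V \subseteq E$ has only finitely many optimal subvarieties.
\end{theorem}

\begin{proof}
Let $K_1 \ni \theta$ be a finitely generated field over which $V$ and all the data fixed in \S\ref{S:motives} and \S\ref{S:standard} are defined. An optimal $Y$ is a component of $V \cap \langle Y \rangle$, so it is defined over $\overline{K}_1$. Suppose there is an infinite family of them. Passing to a subfamily and renumbering coordinates, we may assume that all have dimension $b$, and that $x_1, \dots, x_b$ are algebraically independent on each.

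Choose $\gamma_1, \dots, \gamma_b \in C$ algebraically independent over $K_1$, and let $V' \subseteq V$ be defined by $x_i = \gamma_i$ for $i \leq b$. For each $Y$, choose $x \in (Y \cap V')(\KK)$ generic on $Y$ over $\overline{K}_1$. Let $K$ be the compositum $CK_1$, a finite extension of $C(\theta)$. Put
\[
L := K(x), \qquad U := U(\cR_x), \qquad \fh := \fh(\cR_x).
\]
Then $\langle Y \rangle = \langle x \rangle$, and $\delta(Y) = \dim \fh - b$ by Proposition~\ref{P:log}(a).

Let $h \geq 2$ be minimal such that $\Lambda_x$ has a submodule $\Lambda$ of finite index generated in degree at most $h$. As $\dim H_\Lambda = \dim H_{\Lambda_x}$, the variety $Y$ is a component of $V \cap H_\Lambda$. There are finitely many $\Lambda$ for each $h$, so $h \to \infty$ in our family. From now on $c, c_1, c_2$ denote constants independent of the member $Y$. A quantity is \emph{moderate} if it is at most $h^c$. We discard finitely many members whenever convenient.

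\medskip
\emph{Step 1: inseparability is bounded.} The point $x$ is isolated in the $K$-scheme $V' \cap H_\Lambda$. The inseparable degree of $L/K$ is at most the length of the local ring at $x$ of this scheme over $\KK$. By Proposition~\ref{P:log}(a), that ring is the quotient of $\power{\KK}{u_1, \dots, u_d}$ by the fixed equations of $V'$ evaluated at $x + \Exp(u)$, together with $d(j_0+1)$ additive polynomials of degree at most $p^{j_0}$.

Regard $x$ and the coefficients of these polynomials as parameters in an affine space. The condition that the quotient has length at least $n$ can be tested modulo $(u_1,\dots,u_d)^n$, where it is a rank condition. It therefore defines a closed set. These sets decrease with $n$, so they stabilize, and the finite lengths are bounded. Consequently
\begin{equation}\label{E:insep}
[L(\theta^{1/p^\nu}) : L] \geq p^\nu/c \qquad \text{for all } \nu \geq 0.
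\end{equation}

\medskip
\emph{Step 2: the coset of relations.} Let $X := \bff_x + U$. It is the zero set of the equations $\bl_\ba(\bz) = \bl_\ba(\bff_x)$, where $\ba$ runs through generators of $\Lambda$. These lie in $L[t,\bz]$ and have degree at most $h + c$. By Lemma~\ref{L:systems}(b), $X$ is geometrically irreducible, and by \eqref{E:diff},
\begin{equation}\label{E:X}
X^{(1)} = \Phi X - \bb_x .
\end{equation}
So the property $X_\alpha \neq \emptyset$ is transportable, and $X_\theta$ and $X^{(1)}_\theta$ are nonempty.

For $x' \in E$ and $\by \in \Aff^r$, define
\[
u(x',\by) := \Theta\bigl(\by + \bb_{x'}(\theta)\bigr) \in \Lie E .
\]
If $\bz \in X_\theta$, then $\by = \Phi(\theta)\bz - \bb_x(\theta)$ lies in $X^{(1)}_\theta$, and $u(x,\by) = 0$. Since $X^{(1)}_\theta$ is a coset of $U^{(1)}_\theta$, Proposition~\ref{P:log}(b) gives
\begin{equation}\label{E:key}
u(x,\by) \in \fh \qquad \text{for all } \by \in X^{(1)}_\theta .
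\end{equation}

\medskip
\emph{Step 3: a smallest variety of moderate degree.} Fix a tuple $\eta = (\theta, \dots) \in K^a$ that generates $K$ over $C$ and contains the coefficients of all our fixed data. Let $P := (\eta, x)$. We work over $C$ in the affine space $\Aff^{a+d} \times \Aff^1 \times \Aff^r$, with coordinates $(\xi, t, \by)$. The entries of $\Phi$, $\bb$, and $u$ are regarded as fixed polynomials in these coordinates. Let $\cX \subseteq \Aff^1 \times \Aff^r$ be the closure of $X^{(1)}$ over $\KK$.

Choose an infinite subfamily, and for each member an irreducible closed $C$-variety $\cW$ of moderate degree with $\{P\} \times \cX(\KK) \subseteq \cW(\KK)$. We require the $\cW$ to have a common dimension, as small as possible among all such choices. By B\'ezout's inequality and minimality, the following holds for each $c$ and all but finitely many members:
\begin{equation}\label{E:min}
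\text{if $Q \in C[\xi,t,\by]$ has degree $\leq h^c$ and vanishes on $\{P\} \times \cX$, then $Q|_\cW = 0$.}
\end{equation}

Let $\cV$ be the closure of the projection of $\cW$ to $\Aff^{a+d}$. By \eqref{E:min}, it lies over the curve $S \subseteq \Aff^a$ with generic point $\eta$, and its fiber over $\eta$ is contained in $V'$. Moreover $\cW$ dominates $\cV \times \Aff^1$. Indeed, the closure of the image is cut out by polynomials $\sum Q_i(\xi) t^i$ of moderate degree. Each $Q_i$ vanishes at $P$, and hence on $\cV$ by \eqref{E:min}. Write
\[
\dim \cV = v + 1, \qquad \dim \cW = v + w + 2 .
\]

Let $\tau$ be the ring endomorphism of $C[\xi,t,\by]$ that is the $p$-th power on $C[\xi]$, fixes $t$, and sends $\by$ to $\Phi^{(1)}\by - \bb^{(1)}$. By \eqref{E:X}, it preserves vanishing on $\{P\} \times \cX$. Applying \eqref{E:min} to the images of equations of $\cW$ of moderate degree, we see that the ideal of $\cW$ is $\tau$-stable.

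Let $V^* \subseteq V'$ be a component through $x$ of the fiber of $\cV$ over $\eta$, taken over $\KK$. It has dimension $v$. Let $\cR'$ be the system given by Proposition~\ref{P:Kummer}, and put
\[
U' := U(\cR'), \qquad \fh' := \fh(\cR'), \qquad \epsilon := \dim(\fh + \fh') - \dim \fh .
\]
By that proposition, the generic fiber of $\cW \to \cV \times \Aff^1$ is stable under $U'^{(1)}$. This group is defined over $K(t)$, being cut out by some of the $\bl_\ba$. Taking closures, the generic fiber of $\cW \to S \times \Aff^1$ is also stable under it. Let $W_\theta \subseteq E \times \Aff^r$ be the fiber of $\cW$ over $(\eta,\theta) \in (S \times \Aff^1)(\KK)$. It has dimension at most $v + w$, and by \S\ref{S:fibers} it is stable under $T := (U'^{(1)})_\theta$.

Let $Z := \{ (x',\by) \in W_\theta \mid u(x',\by) \in \fh \}$. Since $\Theta(T) = \fh'$, the fibers of the translation map $Z \times T \to W_\theta$ have dimension at most $\dim (T \cap \Theta^{-1}\fh) = \dim T - \epsilon$. Therefore
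\begin{equation}\label{E:dimZ}
\dim Z \leq v + w - \epsilon .
\end{equation}

\medskip
\emph{Step 4: the auxiliary polynomial.} We claim that
\begin{equation}\label{E:ineq}
\epsilon \leq v
\end{equation}
for all but finitely many members. Suppose instead that $\epsilon \geq v+1$ for infinitely many.

The group $\fh = \fh_\Lambda(\KK)$ is defined by polynomials in $\eta$ and $u$ of degree at most $h+c$. Impose on $\cW$ these equations for $u$, together with the equation $t = \xi_1$. (Recall that $\eta_1 = \theta$.) Let $X_0$ be an irreducible component of $X^{(1)}_\theta$. By \eqref{E:key}, some component of the resulting variety contains $\{(P,\theta)\} \times X_0$. We regard this component as a subvariety $\cZ \subseteq \Aff^{a+d} \times \Aff^r$. It has moderate degree, it projects into $\cV$, and it dominates $S$. By \eqref{E:dimZ}, $\dim \cZ \leq 1 + v + w - \epsilon \leq w$.

Let $c_1$ be a large constant, to be specified below. For an integer $N \geq 1$, let $\nu$ be minimal with $p^\nu > h^{c_1} N$. Choose $v+w+2$ coordinates that are algebraically independent on $\cW$, and consider the polynomials $Q$ of degree at most $N$ in each of them. They form a $C$-vector space of dimension greater than $N^{v+w+2}$, and no nonzero one vanishes on $\cW$.

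The polynomial $(\tau^\nu Q)|_{t = \xi_1}$ has bidegree at most $(cp^\nu N, rN)$ in $(\xi,\by)$. By Lemma~\ref{L:Hilbert}, its restriction to $\cZ$ lies in a space of dimension at most
\[
c\, (\deg \cZ)\, p^{\nu(v+1)} N^{w} \leq h^{c_2} N^{v+w+1},
\]
with $c_2$ independent of $N$. The restriction is semilinear in $Q$ for an automorphism of $C$. So for $N = \lceil h^{c_2} \rceil$ there is a nonzero $Q$ for which it vanishes.

Let $Q_P \in L[t,\by]$ be obtained by putting $\xi = P$ in $Q$. Then $(\tau^\nu Q)_P$ is the composite of $Q_P^{(\nu)}$ with the affine maps $\by \mapsto \Phi^{(i)}\by - \bb_x^{(i)}$, for $1 \leq i \leq \nu$. These maps are invertible at $t = \theta$, and together they carry $X^{(1)}$ onto $X^{(\nu+1)}$. So $Q_P^{(\nu)}$ vanishes on a component of $X^{(\nu+1)}_\theta$. Equivalently, $Q_P$ vanishes on a component of the fiber of $\cX$ over $\alpha := \theta^{1/p^\nu}$.

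Suppose that $Q_P$ does not vanish on $\cX$. Working over $L$, that component of the fiber gives a component of $\cX \cap \{Q_P = 0\}$ whose function field contains $L(\alpha)$. Its degree over $L$ is at least $[L(\alpha):L]$. By \eqref{E:insep} and B\'ezout's inequality over $L$,
\[
p^\nu \leq c\,(h+c)^{r+1} N,
\]
where $c$ does not depend on $c_1$. We choose $c_1$ so large that this is impossible. Then $Q$ vanishes on $\{P\} \times \cX$ and has moderate degree, but it does not vanish on $\cW$. This contradicts \eqref{E:min} and proves \eqref{E:ineq}.

\medskip
\emph{Step 5: conclusion.} Let $\Lambda^* := \Lambda_x \cap \Lambda(\cR')$, which has finite index in $\Lambda(\cR_x \cap \cR')$. For $\ba \in \Lambda^*$, the map $\pi_\ba$ is constant on $V^*$ and zero at $x$. Hence $V^* \subseteq H_{\Lambda^*}$. By Proposition~\ref{P:log}, $\dim H_{\Lambda^*} = \dim \fh + \epsilon$.

Let $Y^*$ be a component of $V \cap H_{\Lambda^*}$ containing $V^*$. It is defined over $\overline{K}_1$ and contains $x$, so it contains $Y$. The variety $V^*$ lies in the fiber of $Y^* \to \Aff^b$ over the generic point $(\gamma_1, \dots, \gamma_b)$, so $\dim Y^* \geq b + v$. By \eqref{E:ineq},
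\[
\delta(Y^*) \leq \dim \fh + \epsilon - b - v \leq \delta(Y).
\]
As $Y$ is optimal, $Y^* = Y$, and so $v = 0$.

Thus $\cV$ is a curve of moderate degree with generic point $P$ and function field $L$. The common pole divisor $D_0$ of the coordinates of $P$ has degree $\deg \cV$. Apply Proposition~\ref{P:Masser} to the points $y_i = \pi_i(x)$, with $D$ a fixed multiple of $D_0$. Their module of relations is $\Lambda_x$, so $h \leq c \log h$. This contradicts $h \to \infty$.
\end{proof}

\subsection{Proofs of the main results}

We use repeatedly that every irreducible closed subvariety of $V$ lies in an optimal one whose defect is no larger.

\begin{proof}[Proof of Theorems~\ref{T:Special} and \ref{T:ZP}]
Standard subvarieties are special by Proposition~\ref{P:dense}. Conversely, let $V$ be special. Its torsion points are standard by Lemma~\ref{L:cosets}. Each therefore lies in an optimal subvariety of defect $0$, which is a standard subvariety contained in $V$. By Theorem~\ref{T:Main} there are finitely many of these. Their union is dense in $V$, so $V$ is one of them.

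Thus the two classes coincide. This gives Theorem~\ref{T:Special}(a) and (b), and Theorem~\ref{T:Main} becomes Theorem~\ref{T:ZP}. In the situation of (c) we take $j_0 = 0$, so that each $H_\Lambda$ is stable under $\phi_t$. Together with Lemma~\ref{L:cosets} this proves (c), because our $t$ is the $t^{p^e}$ of the original module.
\end{proof}

Note that the components of any $\phi_t$-stable closed subgroup are torsion translates of a submodule, and so they are special.

\begin{proof}[Proof of Corollary~\ref{C:Pink}]
A point as in (a) has defect less than $d - \dim V = \delta(V)$. It therefore lies in one of the finitely many optimal subvarieties other than $V$.

For (b), choose $\gamma \in \Gamma^m$ whose entries span $\Gamma \otimes_{\bA} \bk$, and let $H_0 := \langle \gamma \rangle \subseteq E^m$. If $x \in V \cap \Gamma$, then $\phi_a(x) = \sum \phi_{a_i}(\gamma_i)$ with $a \neq 0$. This equation defines a stable subgroup of $E \times E^m$ with finite fibers over $E^m$. Intersecting it with the special subvariety $E \times H_0$ shows that $(x,\gamma)$ has defect at most $\dim H_0$. So $(x,\gamma)$ lies in an optimal subvariety $Y \times \{\gamma\}$ of $V \times \{\gamma\}$ with defect at most $\dim H_0$. There are finitely many such $Y$.

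Let $H := \langle Y \times \{\gamma\} \rangle \subseteq E \times H_0$. Its image in $E^m$ is closed, has dense torsion, and contains $\gamma$, so it equals $H_0$. The fibers of $H \to H_0$ have dimension $\dim H - \dim H_0 \leq \dim Y$. Hence $Y$ is a component of a fiber. It is then a translate of the identity component of $(H - H) \cap (E \times \{0\})$, which is special by Theorem~\ref{T:Special}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Hyper}]
By Corollary~\ref{C:Pink}(a), some dense open $V^\circ \subseteq V$ meets no special subvariety of codimension greater than $\dim V$. Given a point of $V^\circ(k^{\mathrm{sep}})$, let $m$ be the dimension over $K_\rho$ of the span of $u_1, \dots, u_w$ modulo the span of the periods. The point satisfies $w - m$ independent linear relations over $\End(\rho)$, so it lies in a special subvariety of codimension $w - m$. Hence $m \geq w - \dim V$.

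Choose $m$ of the $u_i$ that are linearly independent modulo the span of the periods. The main theorems of \cite{Nam} state that the hyperderivatives of orders $0, \dots, n$ of the periods, the quasi-periods, these $m$ logarithms, and their quasi-logarithms have transcendence degree $(n+1)(r^2/[K_\rho:k] + rm)$ over $\overline{k}$. The corollary follows.
\end{proof}

\end{document}
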